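\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}[lem]{Remark}
\newtheorem{biglem}{Lemma}
\renewcommand{\thebiglem}{\Alph{biglem}}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator*{\avg}{avg}

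\begin{document}

\title[Heat kernels on compact symmetric spaces]{Dimension-free heat kernel bounds\\ on compact symmetric spaces of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the heat kernel of every simply connected compact symmetric space, at all times and all points, up to a factor $C^r$. Here $r$ is the rank and $C$ is an absolute constant, so the bounds are uniform in the dimension. The kernel is compared with the exponential of the classical Calogero--Sutherland action. The result follows from bounds for the Jacobi heat kernel of an arbitrary root system, uniform in all multiplicities $k\ge1/2$. The main tool is a monotonicity formula for the heat kernel of the affine Dunkl Laplacian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $R$ be a reduced irreducible root system spanning a Euclidean space $E$ of dimension $r$, scaled so that $1\le|\alpha|\le2$ for $\alpha\in R$. Write $\alpha(x)=\la\alpha,x\ra$. The hyperplanes $\{\alpha=\pi m\}$, $m\in\ZZ$, are called \emph{mirrors}. The reflections in them generate the affine Weyl group $W$, with fundamental alcove
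$$
A=\{x\in E: 0<\alpha(x)<\pi \textrm{ for all } \alpha\in R_+\}.
$$
Let $k$ be a positive $W$-invariant function on the set of mirrors. Denote by $k'_\alpha$ and $k''_\alpha$ its values on $\{\alpha=\pi m\}$ for even and odd $m$, respectively. Put
$$
\delta(x)=e^{-U(x)}=\mathrm{const}\cdot\prod_{\alpha\in R_+}\Big|\sin\frac{\alpha(x)}2\Big|^{2k'_\alpha}\Big|\cos\frac{\alpha(x)}2\Big|^{2k''_\alpha},
\qquad \max\delta=1.
$$
The \emph{\textbf{Jacobi heat kernel}} $G_t(x,y)$ of $(R,k)$ is the kernel of $e^{tL}$, where $L=\Delta-\nabla U\cdot\nabla$, with respect to the probability measure on $A$ proportional to $\delta\,\dd x$. For $r=1$ it is a constant multiple of the classical kernel $G_t^{a,b}(\cos x,\cos y)$, with $k'=a+1/2$ and $k''=b+1/2$. For geometric values of $k$, the function $G_t(0,\cdot)$ is the heat kernel of a compact symmetric space of rank $r$.

\subsubsection*{\textbf{\emph{Historical background}}}
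In rank one, two-sided bounds with the same exponential factor on both sides were found by Nowak, Sj\"ogren and Szarek \cite{NSS,NSS2}. See \cite{Han,Pl} for recent related results. Nowak, Plewa and Szarek \cite{NPS} made the constants explicit. The ratio of their upper and lower constants is exponential in $a+b$, that is, in the dimension of the space. They attribute this loss to the shape of the comparison function and leave open what the right shape is.

In higher rank, sharp bounds for spaces of non-compact type are due to Anker, Ji and Ostellari \cite{AJ,AO}. Graczyk and Sawyer \cite{GS} treated the Euclidean (Dunkl) setting of type $A$. The constants in these results depend on the space in an unspecified way. In the opposite regime $r\to\infty$, the logarithm of the Euclidean kernel is known for classical root systems up to $o(r^2)$, by work of Matytsin \cite{Ma}, Guionnet and Zeitouni \cite{GZ}, and Huang and McSwiggen \cite{HM}.

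\subsubsection*{\textbf{\emph{Description of present results}}}
We exhibit one comparison function that is accurate for all ranks and dimensions simultaneously. Let $V=\frac14|\nabla U|^2$. Up to an additive constant this is the Calogero--Sutherland potential, and it is convex on $A$. For $x,y\in A$ and $t>0$ define
\begin{equation}\label{action}
S_t(x,y)=\inf_\gamma\int_0^t\Big(\frac{|\dot\gamma|^2}4+V(\gamma)\Big)\dd s,
\qquad
\cS_t(x,y)=S_t(x,y)-\frac{U(x)+U(y)}2,
\end{equation}
the infimum being over paths in $A$ joining $x$ and $y$. The function $\cS_t$ extends continuously to $\overline A\times\overline A$ (Lemma \ref{lem:action}). It takes the place of $|x-y|^2/(4t)$, and $\cS_t(x,y)+U(y)$ is the Freidlin--Wentzell action of the diffusion generated by $L$.

Let $\mathbb M$ be a simply connected compact symmetric space with base point $o$. Let $\Sigma$ be its restricted root system, with multiplicities $m_\alpha$, and let $A=\{0<\alpha<\pi,\ \alpha\in\Sigma_+\}$. Every pair of points of $\mathbb M$ is mapped by an isometry to a pair $(o,\Exp x)$ with $x\in\overline A$. Define $\cS_t$ by \eqref{action}, with $e^{-U}$ proportional to $\prod_{\alpha\in\Sigma_+}(\sin\alpha)^{m_\alpha}$ and $\min U=0$.

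\begin{mthm}\label{thm:sym}
There is an absolute constant $C$ with the following property. Let $\mathbb M$ be a simply connected compact symmetric space of rank $r$ with $\mathrm{Ric}=\lambda g$, and let $K_t$ be its heat kernel. Then for all $t>0$ and $x\in\overline A$,
$$
C^{-r}\le\frac{\vol(\mathbb M)\,K_t(o,\Exp x)}{\big(1+\frac1{\lambda t}\big)^{r/2}\,e^{-\cS_t(0,x)}}\le C^r .
$$
\end{mthm}

The Einstein condition is automatic for irreducible spaces and only fixes the scaling of the factors in general. The estimate includes the whole cut locus. For real, complex and quaternionic Grassmannians of a fixed rank, the constants do not depend on the dimension. On $SU(N)$, of dimension $N^2-1$, it gives $\log K_t$ with error $O(N)$. Powers of a fixed space show that exponential dependence on $r$ cannot be avoided for this comparison function.

Theorem \ref{thm:sym} follows from a result for arbitrary multiplicities. Put
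$$
\kappa=\frac1r\sum_{\alpha\in R_+}(k'_\alpha+k''_\alpha),\qquad
\Xi_t(x,y)=\Big(1+\frac1{\kappa t}\Big)^{r/2}e^{-\cS_t(x,y)}.
$$

\begin{mthm}\label{thm:main}
There is an absolute constant $C$ such that for every $R$, every $k\ge1/2$, all $t>0$ and all $x,y\in\overline A$,
$$
C^{-r}\,\Xi_t(0,y)\le G_t(0,y)\le C^r\,\Xi_t(0,y),
$$
$$
C^{-r}r^{-r/2}\,\Xi_t(x,y)\le G_t(x,y)\le C^r\,\Xi_t(x,y).
$$
\end{mthm}

The factor $r^{-r/2}$ cannot be removed, see Remark \ref{rem:opt}. In rank one, Theorem \ref{thm:main} eliminates the exponential loss of \cite{NPS} for $a,b\ge0$. We do not treat $k<1/2$, and we do not compute a numerical value of $C$.

The proof writes $G_t(x,y)$ as a multiple of the $\ell^1$ norm of the vector $\Phi=(h_t(x,wy))_{w\in W}$, where $h_t$ is the heat kernel of the Dunkl Laplacian of the infinite group $W$. The central fact is that
$$
t\mapsto t^{r/2}e^{\cS_t(x,y)}\|\Phi\|_{\ell^2}\quad\textrm{is non-decreasing.}
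$$
Its limits at $0$ and $\infty$ differ by a factor of at most $C^r$. It then remains to compare the $\ell^1$ and $\ell^2$ norms of $\Phi$.

Several ingredients have known antecedents. The affine Dunkl process was constructed in rank one by Chapon \cite{Ch}. For finite groups, the first-order system of Step B is the one used by R\"osler and de Jeu \cite{RdJ} and Langen \cite{La}, and Lemma \ref{lem:alg} goes back to Dunkl \cite{Du}. Lemma \ref{lem:ground} draws on Lax pairs built from reflections \cite{BCS} and on the correspondence between Gaudin Hamiltonians and the classical Calogero--Moser system \cite{MTV}. The idea that an action of Calogero type governs such kernels in large rank is Matytsin's \cite{Ma}.

\subsubsection*{\textbf{\emph{Applications}}}
The action is homogeneous in $k$, so Theorem \ref{thm:main} relates kernels with different multiplicities. Write $\Gamma^k_t(x)=(1+1/(\kappa t))^{-r/2}G_t(0,x)$.

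\begin{mcor}\label{cor:scal}
Let $m>0$, $k\ge1/2$ and $mk\ge1/2$. Then for all $t>0$ and $x\in\overline A$,
$$
C^{-r(1+m)}\,\Gamma^k_{mt}(x)^m\le\Gamma^{mk}_t(x)\le C^{r(1+m)}\,\Gamma^k_{mt}(x)^m .
$$
\end{mcor}

For $k\equiv1$ one has the heat kernel of a compact Lie group, which is an explicit theta series. Thus the heat kernels of $SU(N)/SO(N)$ and $SU(2N)/Sp(N)$ are given, up to $C^N$, by the square root and the square of the explicit function $\Gamma^1$ for $SU(N)$.

\subsubsection*{\textbf{\emph{Structure of the paper}}}
Section \ref{sec:prel} collects notation and auxiliary facts. Section \ref{sec:class} deals with the action. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, in Steps A--F. Section \ref{sec:app} derives Theorem \ref{thm:sym} and Corollary \ref{cor:scal}.

\section{Technical preliminaries}\label{sec:prel}

\subsection{General notation}
From now on $k\ge1/2$, so that $\kappa\ge1$. The letters $C,c$ denote positive \emph{absolute} constants. The symbol $O(\cdot)$ and the word ``bounded'' allow dependence on $R$, $k$ and other fixed data.

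Let $W_0$ be the stabilizer of $0$ in $W$, let $Q$ be the subgroup of translations, and let $\dot w\in W_0$ be the linear part of $w$. The simple roots are $\alpha_1,\dots,\alpha_r$. For a mirror $H$, let $s_H$ be the reflection, $a_H$ the signed distance to $H$ that is positive on $A$, and $n_H=\nabla a_H$. A point is \emph{regular} if it lies on no mirror.

For $\alpha\in R_+$ and $b\in\{0,\pi\}$, the mirrors $H_m=\{\alpha=b+2\pi m\}$ form a \emph{family}. We have $s_{H_m}=\tau_\alpha^ms_{H_0}$, where $\tau_\alpha$ is the translation by $4\pi\alpha/|\alpha|^2$. Sums over mirrors are taken symmetrically in each family. The partial fraction expansion of the cotangent gives
\begin{equation}\label{gradU}
\nabla U=-2\sum_H\frac{k_Hn_H}{a_H},\qquad \nabla^2U=2\sum_H\frac{k_H\,n_H\otimes n_H}{a_H^2}.
\end{equation}

\subsection{Facts related to root systems}
The classification gives $|R_+|\le2r^2$, $|W_0|\ge r!$ and
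\begin{equation}\label{sparse}
\sum_{j=1}^r|\la\alpha_j,\alpha\ra|\le C,\qquad\alpha\in R.
\end{equation}
Indeed, for classical types a root is orthogonal to all but at most six simple roots, and otherwise $r\le8$. By \eqref{sparse} and Schur's test, $|\sum_ju_j\alpha_j|\le C|u|$ for $u\in\mathbb R^r$.

Irreducibility gives $\sum_{\beta\in R_+}\beta(u)^2=r^{-1}|u|^2\sum_{\beta\in R_+}|\beta|^2$. Since non-zero inner products of roots are at least $1/2$ in modulus, it follows that
\begin{equation}\label{diam}
\diam A\le\pi\sqrt r,\qquad\sum_{\beta\in R_+}|\la\alpha,\beta\ra|\le Cr\quad(\alpha\in R).
\end{equation}
The covolume of $Q$ is $|W_0||A|$, and the Cartan determinant is a positive integer. Hence
\begin{equation}\label{covol}
|W_0|\,|A|\,|\det(\alpha_1,\dots,\alpha_r)|\ge\pi^r .
\end{equation}

Let $\rho_k=\frac12\sum_{\alpha\in R_+}(k'_\alpha+k''_\alpha)\alpha$. The part quadratic in $k$ of the Heckman--Opdam conjugation formula \cite[Part I, Thm.\,2.1.1]{HS} reads
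\begin{equation}\label{HO}
V=\Big|\sum_H\frac{k_Hn_H}{a_H}\Big|^2=\sum_H\frac{k_H^2}{a_H^2}-|\rho_k|^2 .
\end{equation}

\subsection{Facts related to the Jacobi heat kernel}
Let $Z=\int_A\delta\,\dd x$ and $p_t=G_t/Z$. The following is in \cite[Sec.\,3]{RR}.\footnote{The case $k'_\alpha<k''_\alpha$ occurs only in type $C_r$, $r\ge1$. A symmetry of $A$ reduces it to $k'_\alpha>k''_\alpha$.} The $W$-invariant trigonometric polynomials contain an orthogonal basis of eigenfunctions of $L$. The kernel $p_t(x,y)$ extends to a smooth positive function on $(0,\infty)\times E\times E$, $W$-invariant in each variable. Moreover, $e^{tL}1=1$ and $p_t\to1/Z$ as $t\to\infty$.

On $A$, the function $\delta^{1/(2\kappa r)}$ is a geometric mean of positive concave functions, hence concave. This means that $\nabla^2U\ge\nabla U\otimes\nabla U/(2\kappa r)$. So $L$ satisfies the curvature-dimension condition $CD(0,n)$ with $n=(1+2\kappa)r$, on the algebra of smooth $W$-invariant functions. By \cite{BL}, the Li--Yau inequality $|\nabla\log p_t|^2-\partial_t\log p_t\le n/(2t)$ holds. Integrating it along a segment and using \eqref{diam}, we get
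\begin{equation}\label{harnack}
\log\frac{p_{t/2}(z,y)}{p_t(x,y)}\le\frac n2\log2+\frac{|x-z|^2}{2t}\le Cr\,\frac{1+\kappa t}t,\qquad x,y,z\in\overline A.
\end{equation}

\begin{lem}\label{lem:Z}
One has $Z\ge(C\kappa r)^{-r/2}$.
\end{lem}

\begin{proof}
Let $x_*\in A$ be the minimum point of $U$, and let $\mathsf H=\nabla^2U(x_*)$. Polarize \eqref{HO} between $k$ and the constant multiplicity $1$, and evaluate at $x_*$. With \eqref{diam} this gives
$$
\operatorname{tr}\mathsf H=2\sum_H\frac{k_H}{a_H(x_*)^2}=2\la\rho_k,\rho_1\ra\le C\kappa r^2 .
$$
Therefore $\det\mathsf H\le(C\kappa r)^r$.

Let $B$ be the set of $u$ such that $|\la n_H,u\ra|\le a_H(x_*)/2$ for the $r+1$ walls $H$ of $A$. If $u\in B$, then $x_*+2u\in\overline A$. So $a_H\ge a_H(x_*)/2$ on $[x_*,x_*+u]$ for every mirror $H$, and \eqref{gradU} gives $U(x_*+u)\le2\la\mathsf Hu,u\ra$.

Under the Gaussian law proportional to $e^{-2\la\mathsf Hu,u\ra}$, the variable $\la n_H,u\ra/a_H(x_*)$ has variance at most $1/(8k_H)\le1/4$. By \v Sid\'ak's inequality \cite{Si}, the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. Thus $B$ has measure at least $2^{-r-1}$, and $Z\ge c^r(\det\mathsf H)^{-1/2}$.
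\end{proof}

\subsection{Operators on $\ell^2(W)$}
We write $\|\cdot\|$ for the norm of $\ell^2=\ell^2(W)$, and $\|\cdot\|_1$ for the $\ell^1$ norm. Let $(s_Hf)_w=f_{s_Hw}$. Fix orthonormal coordinates in $E$, and for $x\in A$ put
$$
\sB_i=\sum_H\frac{k_Hn_{H,i}}{a_H(x)}\,s_H,\qquad
\sJ_{ij}=\sum_H\frac{k_Hn_{H,i}n_{H,j}}{a_H(x)^2}\,s_H,\qquad
\sJ=\sum_i\sJ_{ii}.
$$
Each family contributes to $\sB_i$ a discrete Hilbert transform composed with a reflection. So these operators are bounded, symmetric and smooth in $x$, and $\partial_j\sB_i=-\sJ_{ij}$.

\begin{lem}\label{lem:alg}
One has $\sum_i\sB_i^2=V+|\rho_k|^2$, $[\sB_i,\sB_j]=0$, and
\begin{equation}\label{key}
[\sB_i,\sJ]+\partial_iV=-2\sum_j\sJ_{ij}\sB_j .
\end{equation}
\end{lem}

\begin{proof}
The $\sB_i$ are convolutions by square-summable functions on $W$, so we may compare coefficients. The coefficient of the identity is given by \eqref{HO} in $\sum_i\sB_i^2$, and it vanishes in $[\sB_i,\sB_j]$. For $g\neq e$ we must show that
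$$
\sum_{s_Hs_{H'}=g}k_Hk_{H'}\frac{\omega(n_H,n_{H'})}{a_Ha_{H'}}=0,
$$
where $\omega$ is the inner product or an alternating form. The terms do not depend on the orientation of the mirrors.

If $g$ is a translation, number the mirrors orthogonal to it consecutively by $m\in\ZZ$, orient them alike, and let $\phi_m=1/a_m$. If $g$ is a rotation, number cyclically the mirrors containing its fixed space, with normals turning by a constant angle. In that case let $\phi_m$ be the cotangent of the angle from the $m$-th mirror to $x$, measured in the normal plane.

In both cases the relevant pairs are $(m+l,m)$ with $l$ fixed, and the sum is a multiple of $\sum_mk_mk_{m+l}(\phi_{m+l}-\phi_m)$. Invariance of $k$ gives $k_{m-l}=k_{m+l}$, so this sum telescopes to zero.

Applying $\partial_i$ to the first identity gives $\partial_iV=-\sum_j(\sJ_{ij}\sB_j+\sB_j\sJ_{ij})$. Applying $\partial_j$ to the second and summing over $j$ gives $[\sB_i,\sJ]=\sum_j(\sB_j\sJ_{ij}-\sJ_{ij}\sB_j)$. Adding these proves \eqref{key}.
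\end{proof}

\section{Estimates related to the classical action}\label{sec:class}

\subsection{Basic properties}
By \eqref{HO}, $V$ is smooth and convex on $A$, and it blows up like the inverse square of the distance to $\partial A$. So paths of finite action between points of $A$ stay away from $\partial A$, and the functional in \eqref{action} is strictly convex. Hence there is a unique minimizer $\gamma$ with $\gamma(0)=y$ and $\gamma(t)=x$, it has no conjugate points, and $S_t(x,y)$ is smooth. With $\xi=\dot\gamma/2$, the Euler--Lagrange and Hamilton--Jacobi equations are
\begin{equation}\label{HJ}
\dot\xi=\nabla V(\gamma),\qquad\nabla_xS_t=\xi(t),\qquad\partial_tS_t=V(x)-|\xi(t)|^2 .
\end{equation}

\begin{lem}\label{lem:action}
For $x,y\in A$ one has $\limsup_{t\to\infty}\cS_t(x,y)\le0$ and $|\nabla_x\cS_t(x,y)|\le\diam A/(2t)$. In particular, $\cS_t$ extends continuously to $\overline A\times\overline A$.
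\end{lem}

\begin{proof}
Along the flow $\dot\gamma=-\nabla U$ the integrand in \eqref{action} equals $-\frac12\frac{\dd}{\dd s}U(\gamma)$, and the flow converges to $x_*$. Run it from $x$ and from $y$ for time $(t-1)/2$, and join the two ends by a segment in unit time. This proves the first claim.

Now let $\gamma$ be the minimizer. Put $\eta=\xi-\frac12\nabla U(\gamma)$ and $z(s)=\gamma(s)-2s\eta(s)$. Then $\nabla_x\cS_t=(x-z(t))/(2t)$, so it suffices to show that $z(t)\in\overline A$. From \eqref{HJ} we get $\dot\eta=-\nabla^2U(\gamma)\eta$, and \eqref{gradU} gives
$$
\dot z=\nabla U(\gamma)+\nabla^2U(\gamma)(\gamma-z)=-2\sum_Hk_H\frac{a_H(z)}{a_H(\gamma)^2}\,n_H,\qquad z(0)=y .
$$
Suppose $z\in\overline A$ lies on a wall $H_0$, with reflection $s_0$ and normal $n_0$. For $H\ne H_0$ we have $a_{s_0H}=a_H\circ s_0$. Pairing $H$ with $s_0H$ gives
$$
\la n_0,\dot z\ra=\sum_{H\ne H_0}k_H\,a_H(z)\,\la n_0,n_H\ra\big[a_H(s_0\gamma)^{-2}-a_H(\gamma)^{-2}\big].
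$$
Every term is non-negative, because $0<a_H(s_0\gamma)=a_H(\gamma)-2a_{H_0}(\gamma)\la n_0,n_H\ra$. So the vector field never points out of $\overline A$, and $\overline A$ is invariant by Nagumo's theorem.
\end{proof}

\subsection{A ground state inequality}
Fix $x,y\in A$ and $t>0$. Let $\sY_i$ be multiplication by $(wy)_i$. Let $\cX$ be the Hilbert space of those $f\in\ell^2$ for which all $\sY_if\in\ell^2$. Define symmetric operators $\cX\to\ell^2$ by
$$
\sA_i=\frac{\sY_i-x_i}{2t}+\sB_i(x).
$$

\begin{lem}\label{lem:ground}
For $f\in\cX$ one has $\sum_i\|\sA_if\|^2\ge|\nabla_xS_t(x,y)|^2\|f\|^2$.
\end{lem}

\begin{proof}
We first construct a positive joint eigenvector. From $wy-s_Hwy=-2a_H(s_Hwy)n_H$ and $a_H(z)=a_H(x)+\la n_H,z-x\ra$ we obtain, at any $x\in A$,
\begin{equation}\label{YJ}
\tfrac12[\sY_i,\sJ]=-\sB_i-\sum_j\sJ_{ij}(\sY_j-x_j).
\end{equation}
In particular $\sJ$ is bounded on $\cX$. Let $\gamma$ be the minimizer, and let $v(s)\in\cX$ solve
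$$
\dot v=\sJ(\gamma(s))\,v,\qquad v(0)=\mathbf 1_{\{e\}} .
$$
The entries of $\sJ$ are non-negative and the reflections generate $W$. Hence all coordinates of $v(t)$ are positive.

Evaluating all operators at $\gamma(s)$, put $\sX_i(s)=\frac12(\sY_i-\gamma_i)+s\sB_i+s\xi_i$. By \eqref{HJ},
$$
\dot\sX_i=\sB_i-2s\sum_j\sJ_{ij}\xi_j+s\,\partial_iV .
$$
Together with \eqref{YJ} and \eqref{key}, this gives $\dot\sX_i+[\sX_i,\sJ]=-2\sum_j\sJ_{ij}\sX_j$. Consequently,
$$
\frac{\dd}{\dd s}(\sX_iv)=\sJ\,\sX_iv-2\sum_j\sJ_{ij}\sX_jv .
$$
This is a linear system with bounded coefficients and zero initial data, so $\sX_iv\equiv0$. At $s=t$ we conclude that $v=v(t)$ satisfies $\sA_iv=-\xi_i(t)v$.

Next, use Lemma \ref{lem:alg} and the relation $a_H(wy)+a_H(s_Hwy)=0$. For $f\in\cX$ they give the pointwise identity
$$
\Big(\sum_i\sA_i^2f\Big)_w=\Big(V(x)+|\rho_k|^2+\frac{|wy-x|^2}{4t^2}\Big)f_w-\frac1t\sum_Hk_Hf_{s_Hw}.
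$$
All series that occur converge absolutely, by the Cauchy--Schwarz inequality. For finitely supported $f$, the arithmetic-geometric mean inequality gives
$$
\sum_{w,H}k_Hf_wf_{s_Hw}\le\sum_w\frac{f_w^2}{v_w}\sum_Hk_Hv_{s_Hw}.
$$
Hence
$$
\sum_i\|\sA_if\|^2\ge\sum_w\frac{f_w^2}{v_w}\Big(\sum_i\sA_i^2v\Big)_w=|\xi(t)|^2\|f\|^2 .
$$
Finitely supported vectors are dense in $\cX$, and the lemma follows.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Step A}
\underline{Construction of the affine Dunkl heat kernel.}

\medskip
For smooth functions on $E$ consider
\begin{align}
T_jf&=\partial_jf+\sum_Hk_Hn_{H,j}\frac{f-f\circ s_H}{a_H},\label{T}\\
\cL f&=\Delta f+\sum_Hk_H\frac{f\circ s_H-f+2a_H\partial_{n_H}f}{a_H^2}.\label{L}
\end{align}
These operators are bounded from a Sobolev space $H^m(E)$ of high order to $L^2(E)$. To see this, use Taylor's formula and the local Sobolev embedding for the terms with $|a_H|\le1$. For the other terms, $\sum_{|a_H|>1}n_H/a_H$ and $\sum_{|a_H|>1}a_H^{-2}$ are bounded, and truncated discrete Hilbert transforms are uniformly bounded on $\ell^2$. The same splitting gives $\|\cL f\|_\infty=O(\|f\|_{C^2})$.

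Identify $L^2(E,\delta\,\dd x)$ with $L^2(A,\delta\,\dd x;\ell^2)$ through $F_w(x)=f(w^{-1}x)$. Then $\cL$ becomes $L+\sM$, where
$$
\sM(x)=\sum_Hk_Ha_H(x)^{-2}(s_H-1)
$$
is a symmetric Markov generator on $W$. Let $P_t$ be the semigroup of the closed form
$$
\mathcal E(F,F)=\int_A\big(\|\nabla F\|^2-\la\sM F,F\ra\big)\delta\,\dd x,
$$
taken with its maximal domain.

If $f\in\bigcap_mH^m(E)$, then $f$ is in the domain of the generator, which acts on it by \eqref{L}. Indeed, $\|\nabla F(x)\|$ and $\la\sM F,F\ra(x)$ are bounded on $A$. Let $F'$ be in the form domain. Integrate by parts with a cutoff whose gradient is $O(1/\epsilon)$ and is supported in the $\epsilon$-neighbourhood $A_\epsilon$ of $\partial A$. Since $k\ge1/2$, we have $\int_{A_\epsilon}\delta=O(\epsilon^2)$. So the error is $O\big((\int_{A_\epsilon}\|F'\|^2\delta)^{1/2}\big)$, which tends to $0$.

The same argument, applied to invariant trigonometric polynomials, shows that the first part of $\mathcal E$ has the semigroup $e^{tL}$. Kato's product formula for sums of closed forms \cite{Ka} therefore gives the strong limit
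\begin{equation}\label{trotter}
P_t=\lim_{n\to\infty}\big(e^{tL/n}e^{t\sM/n}\big)^n .
\end{equation}

By interior elliptic regularity, $P_t$ has a symmetric kernel $h_t$ with respect to $\delta\,\dd x$, smooth at regular points, with $h_t(wx,wy)=h_t(x,y)$. Moreover,
$$
\Phi=\Phi(t,x,y)=\big(h_t(x,wy)\big)_{w\in W}
$$
is a smooth $\ell^2$-valued function on $(0,\infty)\times A\times A$. Put $\Psi=\sqrt{\delta(x)\delta(y)}\,\Phi$. By \eqref{gradU},
\begin{equation}\label{heat}
\partial_t\Psi=\sL\Psi,\qquad\textrm{where}\quad\sL=\delta^{1/2}(L+\sM)\delta^{-1/2}=\Delta-V+\sJ .
\end{equation}

\begin{biglem}\label{lem:A}
Let $x,y\in A$.
\begin{itemize}
\item[(a)] $\Phi\ge0$ and $\|\Phi\|_1=p_t(x,y)$.
\item[(b)] $\liminf_{t\to0}(4\pi t)^{r/2}e^{\cS_t(x,y)}\|\Phi\|\ge1$.
\item[(c)] If $f$ and all its derivatives are bounded, then $P_tf(x)=f(x)+\int_0^tP_s\cL f(x)\,\dd s$.
\end{itemize}
\end{biglem}

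\begin{proof}
Apply \eqref{trotter} to $F=g\,\mathbf 1_{\{e\}}$, with $g\ge0$ concentrating at $y$. Since $e^{s\sM}$ preserves probability vectors, we get $\Phi\ge0$ and $\|\Phi\|_1\le p_t$.

For Schwartz $f$, the identity (c) holds in $L^2$ and gives $\|P_\epsilon f-f\|_\infty=O(\epsilon)$. By continuity, it then holds at every regular point. For general $f$, apply it to $f\chi(\epsilon\,\cdot)$ with a cutoff $\chi$, and use dominated convergence.

Taking $f=1$ shows that $\|\Phi\|_1=p_t$ for every $x$ and almost every $y$. By symmetry the same holds with $x$ and $y$ exchanged. The semigroup property extends the equality to all $x,y\in A$.

For (b), note that $e^{s\sM}\ge\exp(-s\sum_Hk_Ha_H^{-2})I$ entrywise. Let $\Omega$ be an open convex set containing $x$ and $y$, with $\overline\Omega\subset A$. By \eqref{trotter} and domain monotonicity, $\Psi_e$ is at least the Dirichlet heat kernel of $\Delta-V$ in $\Omega$. The Brownian bridge from $x$ to $y$ stays in $\Omega$ with probability tending to $1$ as $t\to0$. Hence
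$$
\Psi_e\ge(1-o(1))(4\pi t)^{-r/2}e^{-|x-y|^2/(4t)}.
$$
It remains to use $S_t\ge|x-y|^2/(4t)$ and $e^{\cS_t}\|\Phi\|=e^{S_t}\|\Psi\|$.
\end{proof}

\subsection{Step B}
\underline{A first-order system for $\Psi$.}

\begin{biglem}\label{lem:B}
One has $\Psi\in\cX$ and $\partial\Psi/\partial x_i=\sA_i\Psi$.
\end{biglem}

\begin{proof}
We first show that $\cL$ commutes with each $T_j$. Put $\sD_i=\partial_i-\sB_i$. Using $\Delta\sB_i=-\partial_i\sJ$ and then \eqref{key}, we find
\begin{equation}\label{LD}
[\sL,\sD_i]=2\sum_j\sJ_{ij}\partial_j+\partial_iV+[\sB_i,\sJ]=2\sum_j\sJ_{ij}\sD_j .
\end{equation}
Represent $f$ by the vector $F_w(x)=\delta(x)^{1/2}f(w^{-1}x)$. For $u\in E$, the function $T_uf=\sum_ju_jT_jf$ is then represented by $\sum_i(\dot wu)_i(\sD_iF)_w$. Since $\dot s_H=I-2n_H\otimes n_H$, the function $\cL T_uf$ is represented by
$$
\sum_i(\dot wu)_i\Big(\sL\sD_iF-2\sum_j\sJ_{ij}\sD_jF\Big)_w .
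$$
By \eqref{LD}, this vector also represents $T_u\cL f$.

Let $\cP_N$ be the space of $f\in L^2(E,\dd x)$ with spectrum in the closed ball of radius $N$ about $0$. By Taylor's formula, each term in \eqref{T} and \eqref{L} is an integral over $\theta\in[0,2]$ of multiples of $(\partial_{n_H}^mf)(x-\theta a_H(x)n_H)$, with $m=1$ or $2$. The linear map $I-\theta n_H\otimes n_H$ is a contraction, so these functions have spectrum in the same ball. The series converge as tempered distributions. Thus $T_j$ and $\cL$ are bounded operators on $\cP_N$, and there $P_t=\sum_nt^n\cL^n/n!$.

Directly from \eqref{L} we have $\cL(x_jf)=x_j\cL f+2T_jf$. Let $f\in\cP_N$ be a Schwartz function. Induction gives $\cL^n(x_jf)=x_j\cL^nf+2nT_j\cL^{n-1}f$, and therefore
$$
P_t(x_jf)=x_jP_tf+2t\,T_jP_tf .
$$
Such $f$, with $N$ arbitrary, are dense in the Schwartz space. So at regular points
$$
2t\,T_jh_t(x,y)=(y_j-x_j)h_t(x,y),
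$$
with $T_j$ acting in $x$. Replacing $y$ by $wy$ gives $2t\,\sD_j\Psi=(\sY_j-x_j)\Psi$. The left-hand side lies in $\ell^2$, and the lemma follows.
\end{proof}

\subsection{Step C}
\underline{The monotonicity formula.}

\begin{biglem}\label{lem:C}
For $x,y\in A$, the function $t\mapsto t^{r/2}e^{\cS_t(x,y)}\|\Phi(t,x,y)\|$ is non-decreasing.
\end{biglem}

\begin{proof}
Differentiating the identity of Lemma \ref{lem:B} gives
$$
\partial_i^2\Psi=\sA_i\partial_i\Psi-\frac{\Psi}{2t}-\sJ_{ii}\Psi .
$$
In particular, $\sA_i\Psi=\partial_i\Psi\in\cX$. Inserting this in \eqref{heat}, the terms with $\sJ$ cancel:
$$
\partial_t\Psi=\Big(\sum_i\sA_i^2-V(x)-\frac r{2t}\Big)\Psi .
$$
Take the inner product with $\Psi$, and apply Lemma \ref{lem:ground} and \eqref{HJ}. This gives
$$
\partial_t\log\|\Psi\|\ge|\nabla_xS_t|^2-V(x)-\frac r{2t}=-\partial_tS_t-\frac r{2t}.\qedhere
$$
\end{proof}

\subsection{Step D}
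\underline{Upper bounds for $\|\Phi\|$ in terms of $\|\Phi\|_1$.}

\medskip
Write $(\Pi f)_w=\avg_{\sigma\in W_0}f_{\sigma w}$, where $\avg$ denotes the arithmetic mean.

\begin{biglem}\label{lem:D}
Let $x,y\in A$.
\begin{itemize}
\item[(a)] $\|\Phi\|\le C^r(1+\kappa t)^{-r/2}p_t(x,y)$.
\item[(b)] $\|\Pi\Phi\|\le C^r|W_0|^{-1/2}(1+\kappa t)^{-r/2}p_t(x,y)$.
\item[(c)] $\limsup_{t\to\infty}t^{r/2}\|\Phi\|\le C^r\kappa^{-r/2}|W_0|^{-1/2}Z^{-1}$.
\end{itemize}
\end{biglem}

\begin{proof}
We use Nash's method \cite{Na}. For a probability vector $f$ on $W$, let $\nu(f)$ be the sum of the squares of the masses of the cosets of $Q$. Put
$$
\mathcal D_x(f)=-\la\sM(x)f,f\ra=\frac12\sum_H\frac{k_H}{a_H(x)^2}\|f-s_Hf\|^2,\qquad
d_\alpha(f)=\sum_{m\ge1}\frac{\|f-\tau_\alpha^mf\|^2}{m^2}.
$$
In each family, $\|f-\tau_\alpha^mf\|\le\|f-s_{H_m}f\|+\|f-s_{H_0}f\|$, and $a_{H_m}\le C(1+|m|)$ on $A$. Hence
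$$
\mathcal D_x(f)\ge c\sum_{\alpha\in R_+}(k'_\alpha+k''_\alpha)\,d_\alpha(f).
$$
There are at most two $W_0$-orbits of roots, so one of them contributes at least $\kappa/2$ to $\kappa$. This orbit spans $E$. Choose a basis in it and average over the images of that basis under $W_0$. We obtain a basis $\beta_1,\dots,\beta_r$ of roots, depending on $f$, such that $\mathcal D_x(f)\ge c\kappa\sum_jd_{\beta_j}(f)$.

The orbits on $W$ of the group generated by the $\tau_{\beta_j}$ are copies of $\ZZ^r$, each contained in a coset of $Q$. On such an orbit, the form $\sum_jd_{\beta_j}$ has Fourier symbol
$$
\sum_j|\theta_j|\big(\pi-|\theta_j|/2\big)\ge\sum_j|\theta_j|,\qquad\theta\in[-\pi,\pi]^r .
$$
The set $\{\sum_j|\theta_j|\le\eta\}$ has normalized measure at most $(\eta/r)^r$. Split Plancherel's formula along this set, take $\eta=C\epsilon/\kappa$, and sum over the orbits. This gives
\begin{equation}\label{nash}
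\|f\|^2\le\frac{\mathcal D_x(f)}\epsilon+\Big(\frac{C\epsilon}{\kappa r}\Big)^r\nu(f),\qquad\epsilon>0 .
\end{equation}

Let $f_s$ solve $\dot f_s=\sM(x(s))f_s$ with $f_0=f$, where $x(s)\in A$ is any piecewise constant path. The coset masses of $f_s$ follow a symmetric Markov chain on $W/Q\cong W_0$, and the rate of each reflection is bounded below. So $\nu(f_s)$ is non-increasing, and $\nu(f_s)\le|W_0|^{-1}+e^{-\mu s}$ with some $\mu>0$ independent of the path. Using \eqref{nash} with $\epsilon=r/s$, we get
$$
\frac{\dd}{\dd s}\big(s^{2r}\|f_s\|^2\big)\le2rs^{2r-1}\Big(\frac C{\kappa s}\Big)^r\nu(f).
$$
Therefore $\|f_t\|^2\le2(C/\kappa t)^r\nu(f)$. Also, $\|f_t\|\le\|f\|$.

Apply \eqref{trotter} to $F=gf$, with $g\ge0$ concentrating at $y$. By Minkowski's inequality, any bound for $\|f_t\|$ that is independent of the path passes to the kernel, with the factor $p_t(x,y)$.

The choice $f=\mathbf 1_{\{e\}}$ gives (a). It also gives (c), if we apply the bound on the interval $[t/2,t]$ and recall that $p_t\to1/Z$. For the uniform distribution on $W_0$ we have $\|f\|^2=\nu(f)=|W_0|^{-1}$. This gives (b) with $\avg_\sigma\Phi_{w\sigma}$ in place of $(\Pi\Phi)_w$. Since $\Phi_w(t,x,y)=\Phi_{w^{-1}}(t,y,x)$, item (b) follows.
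\end{proof}

\subsection{Step E}
\underline{An upper bound for $\|\Phi\|_1$ in terms of $\|\Phi\|$.}

\medskip
Put $\ell=1+\kappa t$. For $\sigma\in W_0$ and $u\in E$, let
$$
\Lambda_\sigma(u)=\sum_{j=1}^r\log\Big(1+\frac{\la\sigma\alpha_j,u\ra^2}{\ell^2}\Big).
$$

\begin{biglem}\label{lem:E}
For $x,y\in A$,
\begin{equation}\label{moment}
\sum_w\Phi_w\avg_{\sigma\in W_0}\Lambda_\sigma(wy-x)\le Cr\,p_t(x,y).
\end{equation}
Consequently, $p_t(x,y)\le C^r|W_0|^{1/2}\ell^{r/2}\|\Phi\|$.
\end{biglem}

\begin{proof}
For $\theta>0$ consider the even $W_0$-invariant function
$$
\psi(u)=\avg_{\sigma\in W_0}\sum_j\big(1-\cos\theta\la\sigma\alpha_j,u\ra\big),
$$
and put $\psi^x=\psi(\cdot-x)$. We have $\psi(u+u')\le2\psi(u)+2\psi(u')$. By \eqref{sparse}, $|\nabla\psi|\le C\theta\sqrt r$.

If $a$ runs through an arithmetic progression with step at least $\pi$, then
$$
\Big|\sum_a\frac{e^{-2ia\eta}-1+2ia\eta}{a^2}\Big|\le C(|\eta|+\eta^2),\qquad\eta\in\mathbb R .
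$$
Indeed, each term with $|a\eta|\le1$ is at most $2\eta^2$ in modulus. The remaining terms are controlled by $\sum a^{-2}\le C(|\eta|+\eta^2)$ and $|\sum a^{-1}|\le|\eta|$. Applying this to each family in \eqref{L} and using \eqref{sparse}, we get
$$
\|\cL\psi^x\|_\infty\le C\kappa r(\theta+\theta^2).
$$

Let $q_s=p_{t-s}(\cdot,y)$, a $W$-invariant function on $E$, and abbreviate $p=p_t(x,y)$. By Lemma \ref{lem:A}, $P_s$ agrees with $e^{sL}$ on invariant functions, and
$$
\frac{\dd}{\dd s}P_s(\psi^xq_s)(x)=P_s\big(q_s\cL\psi^x+2\nabla\psi^x\cdot\nabla q_s\big)(x).
$$
Further, by \eqref{harnack},
$$
\int_0^{t/2}P_s\Big(\frac{|\nabla q_s|^2}{q_s}\Big)(x)\,\dd s=P_{t/2}\Big(q_{t/2}\log\frac{q_{t/2}}p\Big)(x)\le\frac{Cr\ell}t\,p .
$$
Since $P_sq_s(x)=p$, the Cauchy--Schwarz inequality gives
$$
\int_0^{t/2}P_s|\nabla q_s|(x)\,\dd s\le C\sqrt{r\ell}\,p .
$$
As $\psi^x(x)=0$, these estimates combine to give
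\begin{equation}\label{half}
P_{t/2}(\psi^xq_{t/2})(x)\le Cr\big(\ell\theta+\ell^2\theta^2\big)p .
\end{equation}

Now write $\Phi_w=\int_Eh_{t/2}(x,z)h_{t/2}(z,wy)\delta(z)\,\dd z$ and use
$$
\psi(wy-x)\le2\psi(z-x)+2\psi(w^{-1}z-y).
$$
After summation over $w$, the first term gives twice the left-hand side of \eqref{half}. After the substitution $z\mapsto wz$, the second gives the same with $x$ and $y$ exchanged. Thus
$$
\sum_w\Phi_w\,\psi(wy-x)\le Cr(\ell\theta+\ell^2\theta^2)p .
$$
Integrating against $2e^{-\ell\theta}\dd\theta/\theta$ proves \eqref{moment}, because
$$
2\int_0^\infty(1-\cos\theta s)e^{-\ell\theta}\frac{\dd\theta}\theta=\log\Big(1+\frac{s^2}{\ell^2}\Big).
$$

By \eqref{moment}, there is a $\sigma$ with $\sum_w\Phi_w\Lambda_\sigma(wy-x)\le Crp$. The inequalities of Jensen and Cauchy--Schwarz then give
$$
e^{-Cr}p\le\sum_w\Phi_we^{-\Lambda_\sigma(wy-x)}\le\|\Phi\|\Big(\sum_we^{-2\Lambda_\sigma(wy-x)}\Big)^{1/2}.
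$$
We have $|\nabla\Lambda_\sigma|\le C\sqrt r$. So by \eqref{diam}, the function $\Lambda_\sigma(\cdot-x)$ varies by at most $Cr$ on each alcove. Using \eqref{covol}, the last sum is at most
$$
\frac{C^r}{|A|}\int_Ee^{-2\Lambda_\sigma}=\frac{C^r(\pi\ell/2)^r}{|A|\,|\det(\alpha_1,\dots,\alpha_r)|}\le C^r|W_0|\,\ell^r .\qedhere
$$
\end{proof}

\subsection{Step F}
\underline{Estimates of $G_t(x,y)$.}

\begin{biglem}\label{lem:F}
For $x,y\in A$ and $t>0$,
\begin{equation}\label{l2}
(4\pi)^{-r/2}\le t^{r/2}e^{\cS_t(x,y)}\|\Phi\|\le C^r\kappa^{-r/2}|W_0|^{-1/2}Z^{-1}.
\end{equation}
Moreover, $\|\Phi-\Pi\Phi\|\to0$ as $x\to0$ along a ray in $A$.
\end{biglem}

\begin{proof}
By Lemma \ref{lem:C}, the middle expression in \eqref{l2} lies between its limits at $t=0$ and $t=\infty$. The first limit is bounded below by Lemma \ref{lem:A}(b). The second is bounded above by Lemmas \ref{lem:D}(c) and \ref{lem:action}.

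Now fix $t$ and $y$, and let $x=sx_0$ with $x_0\in A$ and $s\to0$. By Lemma \ref{lem:B} and \eqref{gradU},
$$
s\frac{\dd}{\dd s}\Phi_w=\frac{\la x,wy-x\ra}{2t}\Phi_w+\sum_Hk_H\frac{\la n_H,x\ra}{a_H(x)}\big(\Phi_{s_Hw}-\Phi_w\big).
$$
For mirrors through $0$ the quotient equals $1$. Since $\|\Phi\|_1$ is bounded, all the other terms together are $O(s)$ for fixed $w$.

Let $g(s)$ be the restriction of $\Phi-\Pi\Phi$ to a coset $W_0w$. The operator $\sum_{H\ni0}k_H(1-s_H)$ is positive definite on vectors of mean zero on this coset. Hence
$$
s\frac{\dd}{\dd s}|g|\le-\mu|g|+O(s)
$$
for some $\mu>0$. As $g$ is bounded, integrating from $0$ with the factor $s^{\mu-1}$ gives $|g(s)|=O(s)$. Thus $\Phi-\Pi\Phi\to0$ coordinatewise. By \eqref{moment}, the $\ell^1$ tails of $\Phi$ are small uniformly in $x$. So the convergence holds in $\ell^1$, and hence in $\ell^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
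By continuity we may take $x,y\in A$. Lemma \ref{lem:E} and the upper bound in \eqref{l2} give
$$
G_t(x,y)=Zp_t(x,y)\le C^r\Big(\frac{1+\kappa t}{\kappa t}\Big)^{r/2}e^{-\cS_t(x,y)}=C^r\,\Xi_t(x,y).
$$
Lemma \ref{lem:D}(a), the lower bound in \eqref{l2} and Lemma \ref{lem:Z} give
$$
G_t(x,y)\ge c^rZ\Big(\frac{1+\kappa t}t\Big)^{r/2}e^{-\cS_t(x,y)}\ge c^rr^{-r/2}\,\Xi_t(x,y).
$$
Finally, let $x\to0$ along a ray. By Lemma \ref{lem:F}, we may use item (b) of Lemma \ref{lem:D} instead of (a) in the last estimate. This gains the factor $|W_0|^{1/2}\ge(r!)^{1/2}\ge c^rr^{r/2}$. Hence $G_t(0,y)\ge c^r\,\Xi_t(0,y)$.
\end{proof}

\begin{rem}\label{rem:opt}
Comparing the two sides of \eqref{l2} gives $Z\le(C/\kappa r)^{r/2}$. For $x\in A$ and $t\to0$ one has $S_t(x,x)\to0$ and the usual local asymptotics $p_t(x,x)\sim(4\pi t)^{-r/2}/\delta(x)$. So
$$
\frac{G_t(x,x)}{\Xi_t(x,x)}\longrightarrow Z\Big(\frac{\kappa}{4\pi}\Big)^{r/2}\le C^rr^{-r/2}.
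$$
The factor $r^{-r/2}$ in Theorem \ref{thm:main} is therefore necessary.
\end{rem}

\section{Applications}\label{sec:app}

\subsection{Heat kernels on compact symmetric spaces}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
The numerator and the denominator in the statement are both multiplicative under Riemannian products. They are also unchanged when the metric and the time are rescaled together. So we may assume that $\mathbb M$ is irreducible, and that the reduced root system $R=\{\alpha\in\Sigma:2\alpha\notin\Sigma\}$ satisfies $1\le|\alpha|\le2$.

The orbits of the isotropy group are parametrized by $\overline A$, see \cite[Chap.\,VII, Sec.\,8]{He1}. The Riemannian volume projects to a multiple of $\prod_{\alpha\in\Sigma_+}(\sin\alpha)^{m_\alpha}\dd x$, and the radial part of the Laplacian is $L$, see \cite[Chap.\,I, Thm.\,5.10 and Chap.\,II, Prop.\,3.11]{He2}. Here
$$
k'_\alpha=\frac{m_\alpha+m_{\alpha/2}}2\ge\frac12,\qquad k''_\alpha=\frac{m_\alpha}2\ge\frac12,
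$$
with $m_{\alpha/2}=0$ if $\alpha/2\notin\Sigma$. It follows that $\vol(\mathbb M)K_t(o,\Exp x)=G_t(0,x)$.

For $u\in E$ one has $\mathrm{Ric}(u,u)=\sum_{\alpha\in\Sigma_+}m_\alpha\alpha(u)^2$. Taking the trace over $E$ gives
$$
\lambda=\frac1r\sum_{\alpha\in\Sigma_+}m_\alpha|\alpha|^2\in[\kappa/2,4\kappa].
$$
The first estimate of Theorem \ref{thm:main} now completes the proof.
\end{proof}

The heat kernel of a quotient of $\mathbb M$ is a finite sum of values of $K_t$. So Theorem \ref{thm:sym} gives two-sided bounds with the same constants on symmetric spaces of compact type that are not simply connected, such as $SO(N)$ and the real Grassmannians.

\subsection{Change of multiplicity}

\begin{proof}[Proof of Corollary \ref{cor:scal}]
Replacing $k$ by $mk$ multiplies $U$ by $m$ and $V$ by $m^2$. The change of variable $s\mapsto ms$ in \eqref{action} shows that $\cS^{mk}_t=m\,\cS^k_{mt}$. By Theorem \ref{thm:main},
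$$
\big|\log\Gamma^{mk}_t(x)+\cS^{mk}_t(0,x)\big|\le Cr,\qquad\big|\log\Gamma^k_{mt}(x)+\cS^k_{mt}(0,x)\big|\le Cr .
$$
Multiplying the second inequality by $m$ and comparing it with the first gives the result.
\end{proof}

\end{document}
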